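\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notn}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\Om}{\Omega}
\newcommand{\ph}{\varphi}
\newcommand{\hull}[1]{\langle #1\rangle}

\begin{document}

\title{Uniform bounds for unit equations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analog in characteristic $p$ of the theorem of Evertse, Schlickewei and Schmidt. Up to roots of unity, the non-degenerate solutions of $a_1x_1+\dots+a_nx_n=1$ in a multiplicative group of rank $r$ lie in at most $n^{4nr+6n^2}$ translated products of Frobenius orbits. The bound is independent of the field, of the coefficients and of $p$.

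We deduce a uniform Mordell--Lang theorem for tori and a uniform version of Derksen's Skolem--Mahler--Lech theorem. In particular, a two-sided linear recurrence sequence of order $d$ in positive characteristic has either infinitely many zeros or at most $d^{6d^2}$ zeros.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $K$ be an algebraically closed field, let $a_1,\dots,a_n\in K^\times$, and let $\Gamma<(K^\times)^n$ be a subgroup whose rank $r=\dim_\bQ(\Gamma\otimes\bQ)$ is finite. A solution $x\in\Gamma$ of the unit equation
\begin{equation}\label{eq:unit}
a_1x_1+\dots+a_nx_n=1
\end{equation}
is called non-degenerate if no non-empty subsum of the left-hand side vanishes. In characteristic zero, Evertse, Schlickewei and Schmidt \cite{ESS} bounded the number of non-degenerate solutions in terms of $n$ and $r$ alone. Amoroso and Viada \cite{AV} improved the bound to $(8n)^{4n^4(n+r+1)}$.

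From now on $K$ has characteristic $p>0$. The number of solutions can then be infinite. For example, $x+y=1$ has the solutions $(t,1-t)^{p^e}$. Masser \cite{Mas} found that $n-1$ independent powers of the Frobenius map can occur. For finitely generated groups, the theorems of Moosa and Scanlon \cite{MS} and of Derksen and Masser \cite{DM} place the non-degenerate solutions in finitely many families of the form $\gamma_0\gamma_1^{q^{b_1}}\cdots\gamma_m^{q^{b_m}}$, where $q$ is a power of $p$. See also \cite{AB}.

The families in \cite{DM} come with height bounds, which depend on the coefficients and on the generators of the group. Whether they can be counted uniformly is left open in \cite[\S 1]{DM}. For $n=2$, Voloch \cite{Vol} gave a bound in terms of $r$ and $p$ and conjectured that the dependence on $p$ can be removed. This was proved by Koymans and Pagano \cite{KP1}, who also studied the $S$-unit equation in three unknowns \cite{KP2}. We obtain a bound in terms of $n$ and $r$ for every $n$.

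Write $\sqrt\Gamma$ for the group of all points that have a positive power in $\Gamma$.

\begin{introtheorem}[see Theorem \ref{thm:main}]\label{thm:A}
There is a set of at most $n^{4nr+6n^2}$ tuples $(\gamma_0,\dots,\gamma_m)$ of points of $\sqrt\Gamma$, with $0\le m\le n-1$, such that the following holds. Every non-degenerate solution $x\in\Gamma$ of \eqref{eq:unit} can be written, using one of these tuples, as
$$x=\kappa\,\gamma_0\,\gamma_1^{p^{e_1}}\cdots\gamma_m^{p^{e_m}},$$
where $\kappa$ is a torsion point and $e_j\in\bZ$. Moreover, for some power $q>1$ of $p$, all the points
$$\kappa\,\gamma_0\,\gamma_1^{p^{e_1}q^{b_1}}\cdots\gamma_m^{p^{e_m}q^{b_m}},\qquad b_1,\dots,b_m\in\bZ_{\ge0},$$
belong to $\Gamma$ and solve \eqref{eq:unit}.
\end{introtheorem}

\begin{remark*}
We count the tuples, and not the values of $\kappa$ or the residues of the $e_j$. No uniform count of the $\kappa$ is possible, since $x+y=1$ has $q-2$ solutions in the group $(\bF_q^\times)^2$ of rank zero. For the sharpness of $m\le n-1$ see \cite[\S 13]{DM}.
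\end{remark*}

\begin{introcorollary}\label{cor:B}
Modulo torsion, the number of non-degenerate solutions of \eqref{eq:unit} in $\Gamma$ is either infinite or at most $n^{4nr+6n^2}$.
\end{introcorollary}

For two unknowns the method gives a better constant. Part (ii) of the next theorem was proved in \cite{KP1} with the bound $31\cdot19^{r+1}$.

\begin{introtheorem}\label{thm:C}
Let $\Gamma<(K^\times)^2$ have rank $r$.

(i) The solutions of $x+y=1$ in $\Gamma$ with $x\notin\overline{\bF}_p$ lie in at most $3^r$ orbits of the Frobenius automorphism.

(ii) Let $a,b\in K^\times$. If $(a,b)^h\notin\Gamma$ for every $h\ge1$ prime to $p$, then $ax+by=1$ has at most $3^{r+1}$ solutions in $\Gamma$.
\end{introtheorem}

Theorem \ref{thm:main} treats several equations at once. This yields a uniform version of the theorem of Moosa and Scanlon for tori, in which the degrees of the equations play no role.

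\begin{introtheorem}\label{thm:D}
Let $X\subset(K^\times)^n$ be the zero set of Laurent polynomials that have $N\ge2$ terms altogether, and let $\Gamma<(K^\times)^n$ have rank $r$. There is a set of at most $N^{4Nr+7N^2}$ tuples $(H;\gamma_0,\dots,\gamma_m)$, with $H$ an algebraic subgroup, $\gamma_j\in\sqrt\Gamma$ and $m\le N-2$, such that the following holds. Every $x\in X\cap\Gamma$ lies in a coset $\kappa\gamma_0\prod_{j=1}^m\gamma_j^{p^{e_j}}H$, with $\kappa$ torsion and $e_j\in\bZ$. Moreover, for some power $q>1$ of $p$, all the cosets $\kappa\gamma_0\prod_{j=1}^m\gamma_j^{p^{e_j}q^{b_j}}H$ with $b_j\in\bZ_{\ge0}$ are contained in $X$ and meet $\Gamma$.
\end{introtheorem}

Our last application concerns linear recurrences. In characteristic zero, Schmidt \cite{Sch1,Sch2} showed that a linear recurrence sequence with finitely many zeros has a number of zeros bounded in terms of its order $d$. In characteristic $p$, Derksen \cite{Der} described the zero set by arithmetic progressions and sums of $d-2$ powers of $p$. He deduced that, in the absence of progressions, an interval of length $L$ contains $O((\log L)^{d-2})$ zeros. We make both of his statements uniform, and obtain the analog of Schmidt's theorem.

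Call a zero $h$ of a sequence $u$ \emph{periodic} if $u$ vanishes on $h+M\bZ$ for some $M\ge1$.

\begin{introtheorem}\label{thm:E}
Let $u:\bZ\to K$ be a linear recurrence sequence of order $d\ge2$.

(i) The non-periodic zeros of $u$ lie in at most $d^{6d^2}$ sets of the form
$$\{c_0+c_1p^{e_1}+\dots+c_mp^{e_m}\mid e_j\in\bZ\},\qquad c_j\in\bQ,\quad m\le d-2.$$

(ii) Among any $L$ consecutive integers there are at most $d^{6d^2}(2+\log_pL)^{d-2}$ non-periodic zeros.

(iii) If $u$ has finitely many zeros, then it has at most $d^{6d^2}$ zeros.
\end{introtheorem}

\begin{remark*}
In (iii) the sequence has to be indexed by all of $\bZ$. The sequence $(1+t)^{p^s-h}-t^{p^s-h}-1$ over $\bF_p(t)$ has order $3$, and it has exactly $s+1$ zeros $h\ge0$.
\end{remark*}

The proof has two parts. We first count solutions modulo $p$-th powers. Following the characteristic zero arguments of Bombieri, Mueller and Zannier \cite{BMZ} and of Evertse and Zannier \cite{EZ}, we view the exponents as points of a variety cut out by Wronskians and apply B\'ezout's theorem. In characteristic $p$ we show that these points are isolated by means of the Cartier operator.

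We then descend along the fields of $p^e$-th powers, as is done in \cite{Mas,Der,DM}. To keep the count uniform we attach a linear space to each Frobenius factor. Kneser's inequality for coordinatewise products of linear spaces \cite{MZ} shows that fewer than $2n$ steps are needed.

\subsection{Structure of the paper}$ $

Section \ref{sec:prel} sets up the field in which we work.

Section \ref{sec:conn} studies connected subspaces, which encode non-degeneracy. Subsection \ref{subsec:prod} contains the linear algebra, and Subsection \ref{subsec:count} contains the count modulo $p$-th powers.

Section \ref{sec:fact} proves the main result. Subsection \ref{subsec:desc} carries out the descent, whose factors need not lie in $\sqrt\Gamma$. Subsection \ref{subsec:merge} regroups them into points of $\sqrt\Gamma$.

Section \ref{sec:app} derives the results stated above.

\section{Preliminaries and notation}\label{sec:prel}

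\begin{notn}
Let $k=\overline{\bF}_p$. Let $K_0$ be a separable closure of $k((t))$, let $\Om$ be an algebraic closure of $K_0$, and let $\ph$ be the Frobenius automorphism of $\Om$. Put $K_e=\ph^e(K_0)$ for $e\in\bZ$, and $K_\infty=k$. We write $\partial$ for the extension of $d/dt$ to $K_0$.
\end{notn}

\begin{lemma}\label{lem:field}
(i) We have $K_{e+1}\subset K_e$, $\bigcup_{e\in\bZ}K_e=\Om$ and $\bigcap_{e\in\bZ}K_e=k$.

(ii) The kernel of $\partial$ is $K_1$, and $\partial^p=0$.

(iii) If a $k$-linear combination of logarithmic derivatives $\partial g/g$, $g\in K_0^\times$, lies in $\partial K_0$, then it is zero.
\end{lemma}

\begin{proof}
(i) Only the last equality needs an argument. An element of the intersection lies in a finite separable extension $L\cong k((s))$ of $k((t))$. Its $p^e$-th roots are both separable and purely inseparable over $L$, so it lies in $\bigcap_e L^{p^e}=k$.

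(ii) This follows from $K_0=\bigoplus_{i=0}^{p-1}K_1t^i$.

(iii) If $\theta=\partial g/g$, then $(\partial+\theta)^p=g^{-1}\partial^pg=0$ as operators. Jacobson's identity $(\partial+\theta)^p=\partial^p+\theta^p+\partial^{p-1}(\theta)$ gives $\partial^{p-1}\theta=-\theta^p$. (This says that the Cartier operator fixes logarithmic forms.) Write the combination as $\sum v_l\theta_l$, where $v_l\in k$ and the $\theta_l$ are logarithmic derivatives that are linearly independent over $k$. Applying $\partial^{p-1}$, we get $(\sum v_l^{1/p}\theta_l)^p=0$. Hence all the $v_l$ vanish.
\end{proof}

\begin{remark}
A subgroup of finite rank of $(K^\times)^n$ is countable. Thus all the data in the theorems of the introduction, including $\sqrt\Gamma$, are defined over a countable algebraically closed field. Such a field embeds in $\Om$, which has infinite transcendence degree. We may therefore assume that $K=\Om$.
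\end{remark}

\begin{notn}
Fix $n\ge1$. We regard $\Om^{n+1}$, with coordinates $x_0,\dots,x_n$, as an algebra under coordinatewise multiplication. For $I\subset\{0,\dots,n\}$ let $1_I$ be the indicator vector of $I$. For linear subspaces $A,B$ let $AB$ be the span of the products $ab$ with $a\in A$ and $b\in B$. The empty product of subspaces is the line through $(1,\dots,1)$. Put
$$T=\{x\in(\Om^\times)^{n+1}\mid x_0=1\},\qquad T_e=T\cap K_e^{n+1}.$$
Then $T_\infty$ is the torsion subgroup of $T$. Its elements have order prime to $p$.
\end{notn}

Let $A\subset\Om^{n+1}$ be a subspace. Choose a set $S$ of coordinates onto which $A$ projects isomorphically. The \emph{echelon basis} of $A$ consists of the vectors $(c_{si})_{0\le i\le n}$, $s\in S$, that project to the standard basis. The space $A$ is defined over a subfield $L$, that is, spanned by vectors in $L^{n+1}$, if and only if all the $c_{si}$ lie in $L$.

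\begin{defn}
The \textbf{depth} of $A$ is the largest $e\in\bZ\cup\{\infty\}$ such that $A$ is defined over $K_e$. The depth of $z\in T$ is the largest $e$ such that $z\in T_e$. The \textbf{hull} $\hull{A}_e$ is the smallest subspace that contains $A$ and is defined over $K_e$. For a vector $x$ we put $\hull{x}_e=\hull{\Om x}_e$.
\end{defn}

Depths exist by Lemma \ref{lem:field}(i). Note that $\ph(\hull{A}_e)=\hull{\ph A}_{e+1}$.

\section{Connected Subspaces}\label{sec:conn}

The main result of this section is Proposition \ref{prop:count}. It bounds the number of ways, modulo $p$-th powers, to multiply a given subspace by an element of a group of finite rank so that its hull is connected.

\subsection{Products and hulls}\label{subsec:prod}

\begin{defn}
A subspace $A\subset\Om^{n+1}$ is \textbf{connected} if $1_IA\not\subset A$ for every non-empty proper subset $I$ of $\{0,\dots,n\}$. A point $x\in T$ is \textbf{connected} if $\hull{x}_\infty$ is connected.
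\end{defn}

A connected subspace has dimension between $1$ and $n$, and it lies in no coordinate hyperplane. Connectedness of subspaces is preserved by $\ph$ and by multiplication by elements of $T$.

Given an echelon basis of $A$, form the graph on $\{0,\dots,n\}$ in which $s\in S$ is joined to $i\notin S$ when $c_{si}\ne0$. Every component $I$ of this graph satisfies $1_IA\subset A$. So the graph of a connected subspace is connected.

\begin{lemma}\label{lem:nondeg}
Let $x\in T$ and $\kappa_i\in k^\times$. If $\sum_{i=0}^n\kappa_ix_i=0$ and no non-empty proper subsum vanishes, then $x$ is connected.
\end{lemma}

\begin{proof}
The space $\hull{x}_\infty$ lies in the hyperplane $\sum\kappa_iy_i=0$. For non-empty proper $I$, the vector $1_Ix$ does not lie in this hyperplane.
\end{proof}

\begin{lemma}\label{lem:hull}
Let $A,B$ be subspaces and let $e\in\bZ\cup\{\infty\}$.

(i) If $B$ is defined over $K_e$, then $\hull{AB}_e=\hull{A}_eB$.

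(ii) If $AB$ or $\hull{A}_e$ is connected, then $A$ is connected.
\end{lemma}

\begin{proof}
(i) The right-hand side is defined over $K_e$ and contains $AB$. Conversely, the subspace $\{v\mid vB\subset\hull{AB}_e\}$ is defined over $K_e$ and contains $A$.

(ii) Suppose that $1_IA\subset A$. Then $1_IAB\subset AB$, and $1_I\hull{A}_e=\hull{1_IA}_e\subset\hull{A}_e$ by (i).
\end{proof}

\begin{defn}
A subspace $A$ is \textbf{normalized} if none of the spaces $zA$, $z\in T$, has greater depth than $A$.
\end{defn}

\begin{lemma}\label{lem:norm}
If $A$ is connected, then $\beta A$ is normalized for some $\beta\in T$.
\end{lemma}

\begin{proof}
Fix $S$ and a spanning tree of the graph of $A$. Passing from $A$ to $zA$ replaces $c_{si}$ by $c_{si}z_i/z_s$. Hence there is a unique $\beta\in T$ such that the entries of $\beta A$ on the edges of the tree are all $1$. Its coordinates are Laurent monomials in the $c_{si}$, so the depth of $\beta A$ is at least that of $A$. By uniqueness, the same construction applied to $zA$ gives the same space $\beta A$. Thus the depth of $\beta A$ is at least that of $zA$.
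\end{proof}

The next lemma is a case of Kneser's theorem for products of codes, due to Mirandola and Z\'emor \cite{MZ}. We recall its short proof, which goes back to \cite{HLX}.

\begin{lemma}\label{lem:kneser}
If $AB$ is connected, then $\dim AB\ge\dim A+\dim B-1$.
\end{lemma}

\begin{proof}
Both $A$ and $B$ are connected, so they contain invertible vectors. Fix an invertible $a\in A$ and start with $(A',B')=(a^{-1}A,aB)$. As long as $bA'\not\subset B'$ for some invertible $b\in B'$, replace the pair by $(A'\cap b^{-1}B',B'+bA')$. This lowers $\dim A'$. It preserves $\dim A'+\dim B'$ and the conditions $1\in A'$, $aB\subset B'$ and $A'B'\subset AB$.

The invertible vectors of $B'$ span $B'$, so at the end $A'B'\subset B'$. Let $V_a=B'$, and let $H_a$ be the algebra generated by $A'$. Then
$$aB\subset V_a\subset AB,\qquad H_aV_a=V_a,\qquad \dim V_a+\dim H_a\ge\dim A+\dim B.$$
A unital subalgebra of $\Om^{n+1}$ is spanned by the indicator vectors of a partition, so there are finitely many of them. Hence there is an $H$ such that the vectors $a$ with $H_a=H$ span $A$. The sum of the corresponding $V_a$ is $AB$, which is therefore stable under $H$. Since $AB$ is connected, $\dim H=1$.
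\end{proof}

\subsection{Counting modulo $p$-th powers}\label{subsec:count}

\begin{prop}\label{prop:count}
Let $\Delta<T$ have rank at most $r$, let $A$ be a subspace defined over $K_0$, and let $1\le\rho\le n$. The points $z\in\Delta\cap T_0$ for which $\hull{zA}_1$ is connected of dimension $\rho$ lie in at most $\binom{\rho+1}{2}^r$ cosets of $T_1$. Consequently, those for which $\hull{zA}_1$ is connected lie in at most $n^{2r+1}$ cosets.
\end{prop}

\begin{proof}$ $

Step 1. Passing to logarithmic derivatives.

The map $\lambda(z)=(\partial z_i/z_i)_i$ is a homomorphism $T_0\to K_0^{n+1}$ with kernel $T_1$. It kills the torsion. Thus $\lambda(\Delta\cap T_0)$ is an $\bF_p$-vector space which is a quotient of a torsion-free group of rank at most $r$, and its dimension is at most $r$. Let $V\subset K_0^{n+1}$ be its span over $k$. Then $\dim_kV\le r$, and $\omega_0=0$ for all $\omega\in V$.

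For $\omega\in V$ define an operator on $K_0^{n+1}$ by $\nabla_\omega v=\partial v+\omega v$. Fix a basis $(a_l)$ of $A$ in $K_0^{n+1}$. The coordinates of $\nabla_\omega^ja_l$ are $K_0$-valued polynomial functions on $V$ of degree at most $j$.

Put $D=\binom{\rho+1}{2}$. Consider all matrices with rows
$$\nabla_\omega^{j_0}a_{l_0},\ \dots,\ \nabla_\omega^{j_\rho}a_{l_\rho},\qquad j_0+\dots+j_\rho\le D,$$
and expand their minors of size $\rho+1$ in a basis of $K_0$ over $k$. The coefficients are polynomials on $V$ of degree at most $D$. Let $Y\subset V$ be the $k$-scheme they define. By B\'ezout's inequality \cite[Example 12.3.1]{Ful}, $Y$ has at most $D^r$ isolated points. It remains to show that $\omega=\lambda(z)$ is an isolated point of $Y$ whenever $\hull{zA}_1$ is connected of dimension $\rho$.

\smallskip
Step 2. The point $\omega$ lies on $Y$.

A $K_0$-subspace of $K_0^{n+1}$ is stable under $\partial$ if and only if $\partial$ kills its echelon basis, that is, if and only if it is defined over $K_1$. Since $\nabla_\omega=z^{-1}\partial z$, the vectors $\nabla_\omega^ja_l$ span the space $B=z^{-1}\hull{zA}_1$. This space is connected of dimension $\rho$. In particular $\omega\in Y$.

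\smallskip
Step 3. The tangent space of $Y$ at $\omega$ is zero.

Define $h_1,h_2,\dots$ successively, letting $h_l\ge0$ be the least integer such that $\nabla_\omega^{h_l}a_l$ lies in the span of the vectors $\nabla_\omega^ja_{l'}$ with $l'\le l$ and $j<h_{l'}$. The vectors $\nabla_\omega^ja_l$ with $j<h_l$ form a basis of $B$. So $\sum h_l=\rho$, and for every $l$ we have
\begin{equation}\label{eq:orders}
h_l+\sum_{l'}\binom{h_{l'}}{2}\le\rho+\binom{\rho}{2}=D.
\end{equation}

Let $\eta\in V$ be a tangent vector. Put $R=K_0[\epsilon]/(\epsilon^2)$ with $\partial\epsilon=0$, and let $\tilde\omega=\omega+\epsilon\eta$. The vectors $\nabla_{\tilde\omega}^ja_l$ with $j<h_l$ are a basis of a direct summand $M$ of $R^{n+1}$ that lifts $B$. If we append the row $\nabla_{\tilde\omega}^{h_l}a_l$ to this basis, then by \eqref{eq:orders} all the maximal minors vanish. Hence $\nabla_{\tilde\omega}^{h_l}a_l\in M$, and $M$ is stable under $\nabla_{\tilde\omega}$.

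Lift an echelon basis of $B$ to the basis $m_s=(c_{si})_i$, $s\in S$, of $M$ that projects to the standard basis of $R^S$. Comparing the coordinates in $S$, we find that $\nabla_{\tilde\omega}m_s=\tilde\omega_sm_s$. Therefore
$$\partial c_{si}=(\tilde\omega_s-\tilde\omega_i)c_{si}.$$
Suppose that $s$ and $i$ are joined in the graph of $B$. Then $c_{si}=c(1+\epsilon g)$ with $c\in K_0^\times$ and $g\in K_0$. Dividing the last equation by $c_{si}$ and taking the coefficient of $\epsilon$, we get $\partial g=\eta_s-\eta_i$. Lemma \ref{lem:field}(iii) now gives $\eta_s=\eta_i$. The graph is connected and $\eta_0=0$, so $\eta=0$.

This proves the first assertion. The second follows from $\binom{\rho+1}{2}\le n^2$.
\end{proof}

\section{Factorization Of Connected Points}\label{sec:fact}

Here is an outline of the argument. We write a connected point as a product of Frobenius powers of known factors and of an unknown remainder. Each factor carries a linear space, within which it can be moved without destroying any $k$-linear relation. At each step we look at the least depth that occurs. Proposition \ref{prop:count} leaves few possibilities for the remainder at that depth, and we combine this information with the factors of that depth into one new factor. The new factor does not depend on the value of the depth. This is why the number of outcomes is bounded, although the depths are not.

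\subsection{Descent}\label{subsec:desc}

\begin{defn}
A \textbf{factor} is a pair $(g,A)$, where $A$ is a normalized connected subspace of dimension at least $2$ and of depth $0$ or $\infty$, and $g\in A\cap T$.

A \textbf{presentation} of a connected point $x\in T$ consists of a list of factors $(g_j,A_j)_{j=1}^m$, integers $e_j$ and a point $z\in T$ such that
$$x=z\prod_{j=1}^m\ph^{e_j}(g_j)\qquad\text{and}\qquad P:=z\prod_{j=1}^m\ph^{e_j}(A_j)\subset\hull{x}_\infty.$$
It is \textbf{final} if $z$ and all the $A_j$ have depth $\infty$.
\end{defn}

\begin{lemma}\label{lem:size}
In every presentation, each product of some of the spaces $\ph^{e_j}(A_j)$ is connected, and $\sum_j(\dim A_j-1)\le n-1$. In particular $m\le n-1$.
\end{lemma}

\begin{proof}
We have $x\in P\subset\hull{x}_\infty$, so $\hull{P}_\infty=\hull{x}_\infty$. By Lemma \ref{lem:hull}(ii), $P$ and all the partial products are connected. Repeated use of Lemma \ref{lem:kneser} gives $\sum_j(\dim A_j-1)\le\dim P-1\le n-1$.
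\end{proof}

\begin{theorem}\label{thm:descent}
Let $\Delta<T$ have rank at most $r$. There is a set of at most $n^{(2n-2)(2r+3n-2)}$ lists of factors such that every connected $x\in\Delta$ has a final presentation whose list is in this set.
\end{theorem}

\begin{proof}
Start from the presentation with the empty list and $z=x$.

\smallskip
Step 1. Modifying a presentation that is not final.

Let $e\in\bZ$ be the least of the depths of $z$ and of the spaces $\ph^{e_j}(A_j)$. Let $J$ be the possibly empty set of $j$ such that $A_j$ has depth $0$ and $e_j=e$. Put
$$A=\prod_{j\in J}A_j,\qquad g=\prod_{j\in J}g_j,\qquad w=\ph^{-e}(z)\in T_0.$$
For $j\notin J$ the space $\ph^{e_j}(A_j)$ is defined over $K_{e+1}$. So Lemma \ref{lem:hull}(i) gives
$$\hull{P}_{e+1}=\ph^e\big(\hull{wA}_1\big)\prod_{j\notin J}\ph^{e_j}(A_j).$$
This space contains $x$ and lies in $\hull{x}_\infty$. By Lemma \ref{lem:hull}(ii) it is connected, and so is $\hull{wA}_1$.

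Let $\Delta'$ be the group generated by $\Delta$ and $g_1,\dots,g_m$. Its rank is at most $r+n-1$, and $w\in\sqrt{\Delta'}\cap T_0$. By Proposition \ref{prop:count} we can write $w=uw'$, where $w'\in T_1$ and $u$ belongs to a set of at most $n^{2r+2n-1}$ elements of $T_0$. This set depends only on $\Delta$, the list and $J$.

Put $B=\hull{uA}_1$. Then $\hull{wA}_1=w'B$, so $B$ is connected, and $ug\in B$. We also have $\dim B\ge2$. This is clear if $J\ne\emptyset$. If $J=\emptyset$, then $z$ has depth $e$, so $u\notin T_1$ and the line $uA=\Om u$ is not defined over $K_1$.

By Lemma \ref{lem:norm} we can choose $\beta\in T$ and $f\in\bZ$, depending only on $B$, such that
$$(g',A')=\big(\ph^{-f}(\beta ug),\ \ph^{-f}(\beta B)\big)$$
is a factor. Delete the factors indexed by $J$, add $(g',A')$ with exponent $e+f$, and replace $z$ by $\ph^e(w'\beta^{-1})$. The product of the points is still $x$, and the product of the spaces is now $\hull{P}_{e+1}$. We have thus obtained a new presentation of $x$.

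\smallskip
Step 2. Termination.

Define the weight of a list to be $\sum_j(2\dim A_j-3)$. By Lemma \ref{lem:size}, a non-empty list that occurs in a presentation has weight at most $2n-3$. We check that Step 1 increases the weight.
\begin{itemize}
\item If $J=\emptyset$, we have added a factor and deleted none.
\item If $|J|=1$, then $A$ is normalized of depth $0$. So $uA$ is not defined over $K_1$, and $\dim B>\dim A$.
\item If $|J|\ge2$, then $\dim B-1\ge\dim A-1\ge\sum_{j\in J}(\dim A_j-1)$ by Lemmas \ref{lem:size} and \ref{lem:kneser}. So the weight increases by at least $|J|-1$.
\end{itemize}
Hence for $n\ge2$ we reach a final presentation after at most $2n-3$ modifications. For $n=1$ no non-empty list can occur, so the initial presentation is final and the theorem holds.

\smallskip
Step 3. Counting the lists.

Let $n\ge2$. The new list in Step 1 is determined by the old list, $J$ and $u$. So every list has at most
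$$2^{n-1}n^{2r+2n-1}\le Q:=n^{2r+3n-2}$$
successors. The number of lists that we can reach is at most $1+Q+\dots+Q^{2n-3}\le Q^{2n-2}$.
\end{proof}

\subsection{Regrouping the factors}\label{subsec:merge}$ $

By a \emph{pattern} on $\{0,\dots,m\}$ we mean a partition of this set, together with a prescribed integer value of $e_i-e_j$ for all $i,j$ that lie in the same part.

\begin{lemma}\label{lem:merge}
Let $V$ be a $\bQ$-vector space, let $W\subset V$ be a $\bZ_{(p)}$-submodule, and let $v_0,\dots,v_m\in V$. There is a set of at most $(m+1)^{2m}$ patterns with the following property. Every $(e_0,\dots,e_m)\in\bZ^{m+1}$ with $\sum_jp^{e_j}v_j\in W$ fits a pattern from this set such that $\sum_{j\in I}p^{e_j}v_j\in W$ for each of its parts $I$.
\end{lemma}

\begin{proof}
Fix a basis of $V/\bQ W$, and define a function $\nu$ on $V$ as follows.
\begin{itemize}
\item If $v\notin\bQ W$, then $\nu(v)=(0,h)$, where $h$ is the least $p$-adic valuation of a coordinate of $v$ in $V/\bQ W$.
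\item If $v\in\bQ W\setminus W$, then $\nu(v)=(1,-h)$, where $h$ is the least integer with $p^hv\in W$.
\item If $v\in W$, then $\nu(v)=\infty$.
\end{itemize}
Order the values lexicographically, with $\infty$ the largest. Then $\nu(v\pm v')\ge\min(\nu(v),\nu(v'))$. Moreover, for given $v$ and $v'$, an equality $\nu(p^ev)=\nu(p^{e'}v')<\infty$ determines $e-e'$.

Start with the partition into singletons. Suppose that the sum over some part is not in $W$. Since the total sum is in $W$, the least value of $\nu$ on these sums is attained by two different parts. Merge these two parts. By the previous paragraph, the differences $e_i-e_j$ in the new part are determined by the old pattern and by the pair of parts. The process stops after at most $m$ merges, so it has at most $\big(\binom{m+1}{2}+1\big)^m\le(m+1)^{2m}$ outcomes.
\end{proof}

\begin{notn}
Let $n=n_1+\dots+n_s$ with $s\ge1$ and $n_i\ge1$. Let $\bT=T^{(1)}\times\dots\times T^{(s)}$, where $T^{(i)}$ is the group $T$ formed with $n_i$ in place of $n$. We call $y=(y^{(1)},\dots,y^{(s)})\in\bT$ connected if every $y^{(i)}$ is connected. We put $\hull{y}=\hull{y^{(1)}}_\infty\times\dots\times\hull{y^{(s)}}_\infty$.
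\end{notn}

\begin{theorem}\label{thm:main}
Let $\Gamma<\bT$ have rank at most $r$, and let $a\in\bT$. There is a set of at most $n^{4nr+6n^2}$ tuples $(\gamma_0,\dots,\gamma_m)$ of points of $\sqrt\Gamma$, with $m\le n-s$ and with $\gamma_1,\dots,\gamma_m$ of infinite order, such that the following holds.

For every $x\in\Gamma$ with $ax$ connected there are a tuple from this set, a torsion point $\kappa$, integers $e_j$ and a power $q>1$ of $p$ for which the points
$$x_b=\kappa\,\gamma_0\prod_{j=1}^m\gamma_j^{p^{e_j}q^{b_j}},\qquad b\in\bZ_{\ge0}^m,$$
satisfy $x_{(0,\dots,0)}=x$, $x_b\in\Gamma$ and $ax_b\in\hull{ax}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:descent} in each $T^{(i)}$ to the projection of the group generated by $\Gamma$ and $a$. This projection has rank at most $r+1$. Concatenating the lists, we get at most $n^{(2n-2)(2r+3n)}$ lists $(g_j,A_j)_{j=1}^\ell$, where $\ell\le n-s$ and we view each $g_j$ as a point of $\bT$. If $ax$ is connected, then for one of these lists
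$$x=\kappa\,a^{-1}\prod_{j=1}^\ell g_j^{p^{f_j}},$$
where $\kappa$ is torsion and the $f_j$ are the exponents of the final presentations.

Choose a power $q_0>1$ of $p$ such that all the $A_j$ are defined over $\bF_{q_0}$. Then $g_j^{q_0^c}\in A_j$ for every $c\ge0$. By the definition of a presentation,
\begin{equation}\label{eq:pump}
\kappa\prod_{j=1}^\ell g_j^{p^{f_j}q_0^{c_j}}\in\hull{ax}\qquad\text{for all }c_1,\dots,c_\ell\ge0.
\end{equation}

The quotient $V$ of $\bT$ by its torsion is a $\bQ$-vector space. Let $W$ be the $\bZ_{(p)}$-span of the image of $\Gamma$. Put $g_0=a^{-1}$ and $f_0=0$, and apply Lemma \ref{lem:merge} to the images of $g_0,\dots,g_\ell$. For each list this gives at most $n^{2n-2}$ patterns. For a part $I$ of a pattern, with least element $i$, put
$$\gamma_I=\prod_{j\in I}g_j^{p^{f_j-f_i}},\qquad e_I=f_i.$$
The point $\gamma_I$ depends only on the list and on the pattern, and $x=\kappa\prod_I\gamma_I^{p^{e_I}}$.

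The image of $\gamma_I^{p^{e_I}}$ lies in $W$, and torsion points have order prime to $p$. Hence there is an $h\ge1$ prime to $p$ such that $\gamma_I^{p^{e_I}h}\in\Gamma$ for all $I$. In particular $\gamma_I\in\sqrt\Gamma$.

Let $\gamma_0$ be the point attached to the part that contains $0$. Among the other $\gamma_I$, let $\gamma_1,\dots,\gamma_m$ be those of infinite order, and absorb the remaining ones into $\kappa$. Let $q>1$ be a power of $q_0$ with $q\equiv1\pmod h$. Then
$$x_b=x\prod_{j=1}^m\gamma_j^{p^{e_j}(q^{b_j}-1)}\in\Gamma,$$
and $ax_b\in\hull{ax}$ by \eqref{eq:pump}. The number of tuples is at most $n^{(2n-2)(2r+3n+1)}\le n^{4nr+6n^2}$.
\end{proof}

\section{Applications}\label{sec:app}

In each application of Theorem \ref{thm:main} we split a vanishing sum into minimal vanishing subsums. By Lemma \ref{lem:nondeg}, each of them gives a connected point.

\subsection{The unit equation}

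\begin{proof}[Proof of Theorem \ref{thm:A}]
Identify $(\Om^\times)^n$ with $T$, and put $a=(1,a_1,\dots,a_n)$. If $x$ is a non-degenerate solution, then $ax$ is connected by Lemma \ref{lem:nondeg}, and $\hull{ax}_\infty$ lies in the hyperplane $y_0=y_1+\dots+y_n$. Now apply Theorem \ref{thm:main} with $s=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
If Theorem \ref{thm:main} gives $m=0$ for every non-degenerate solution, we are done. Suppose that it gives $m\ge1$ for a non-degenerate solution $x$, and put $\delta=\gamma_1^{p^{e_1}}$. The points $x\delta^{q^b-1}$, $b\ge0$, are solutions in $\Gamma$, and they are distinct modulo torsion. We show that infinitely many of them are non-degenerate.

For a non-empty $I\subset\{1,\dots,n\}$ let $H_I$ be the hyperplane $\sum_{i\in I}a_ix_i\delta_i^{-1}y_i=0$. Since $x$ is non-degenerate, $\delta\notin H_I$. The span of $H_I\cap K_e^{n+1}$ decreases with $e$. So for large $e$ it equals a fixed space $H_I'$, which is defined over $k$. Replacing $q$ by a power, we may assume that all the $H_I'$ are defined over $\bF_q$. If $b$ is large and $\delta^{q^b}\in H_I$, then $\delta^{q^b}\in H'_I$. This gives $\delta\in H'_I$, a contradiction. Hence $x\delta^{q^b-1}$ is non-degenerate for all large $b$.
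\end{proof}

\subsection{The equation $ax+by=1$}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(i) The Frobenius orbit of a solution with $x\notin k$ contains a point $z=(1,z_1,z_2)\in\sqrt\Gamma$ of depth $0$. The space $\hull{z}_1$ is not a line, so it is the plane $y_0=y_1+y_2$, which is connected. By Proposition \ref{prop:count} with $\rho=2$, there are at most $3^r$ possibilities for $\omega_i=\partial z_i/z_i$, $i=1,2$. We have
$$z_1+z_2=1,\qquad \omega_1z_1+\omega_2z_2=0.$$
If $\omega_1=\omega_2$, then both vanish, which contradicts $z\notin T_1$. So these two equations determine $z$.

(ii) Put $c=(a,b)$. The solutions correspond to the solutions $z$ of $x+y=1$ in the coset $c\Gamma$, which lies in a group of rank at most $r+1$. Such a $z$ is not torsion, since otherwise a power of $c$ with exponent prime to $p$ would lie in $\Gamma$. If both $z$ and $z^{p^e}$ lay in $c\Gamma$, with $e\ge1$, then $c^{p^e-1}$ would lie in $\Gamma$. Thus each Frobenius orbit contains at most one such $z$, and (i) applies.
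\end{proof}

\subsection{Subvarieties of tori}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $x\in X\cap\Gamma$. Split the terms of each polynomial into blocks that form minimal vanishing subsums at $x$. There are at most $N^N$ possible partitions of the $N$ terms, and we fix one.

Divide the terms of each block by its first term. This defines a group $\bT$ of dimension at most $N-1$, a monomial homomorphism $\psi:(\Om^\times)^n\to\bT$ and a point $a\in\bT$, such that $a\psi(x)$ is connected. Every point $y$ with $a\psi(y)\in\hull{a\psi(x)}$ makes all the blocks vanish, so it lies in $X$. Put $H=\ker\psi$, and apply Theorem \ref{thm:main} to $\psi(\Gamma)$ and $a$.

The conclusion of that theorem still holds if we multiply the $\gamma_j$ by torsion points, provided that we adjust $\kappa$ and replace $q$ by a power. So we may assume that $\gamma_j\in\psi(\sqrt\Gamma)$. Then $\kappa$ is a torsion point in the image of $\psi$, and hence it is the image of a torsion point. Lifting $\kappa$ and the $\gamma_j$ gives the required cosets. The number of tuples is at most $N^N\cdot N^{4Nr+6N^2}\le N^{4Nr+7N^2}$.
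\end{proof}

\subsection{Linear recurrence sequences}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Write
$$u(h)=\sum_{l=1}^d\binom{h}{j_l}\beta_l\alpha_l^h,$$
where $0\le j_l<d$, $\beta_l\in\Om$, and the $\alpha_l\in\Om^\times$ need not be distinct. Since $p^{d-1}\ge d$, the binomial coefficients, as elements of $\bF_p$, depend only on $h$ modulo $p^{d-1}$.

Let $h$ be a non-periodic zero. Then not all the terms vanish at $h$. Split the non-zero terms into minimal vanishing subsums. Each block has at least two terms, so there are at most $d^d$ possibilities for the collection of blocks. We fix one.

The ratios of the $\beta_l$ and of the $\alpha_l$ within the blocks define points $a$ and $\alpha$ of a group $\bT$ with $n\le d-1$. By Lemma \ref{lem:nondeg}, $a\alpha^h$ is connected. The relations in the blocks have coefficients in $\bF_p$, and therefore
\begin{equation}\label{eq:zero}
u(h')=0\quad\text{whenever}\quad h'\equiv h\pmod{p^{d-1}}\ \text{ and }\ a\alpha^{h'}\in\hull{a\alpha^h}.
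\end{equation}
As $h$ is not periodic, it follows that $\alpha$ has infinite order.

Apply Theorem \ref{thm:main} with $\Gamma=\alpha^\bZ$. Taken over all collections of blocks, the number of tuples is at most
$$C:=d^d\cdot d^{4(d-1)+6(d-1)^2}=d^{6d^2-7d+2}.$$
Modulo torsion we have $\gamma_j=\alpha^{c_j}$, where $c_j\in\bQ$ and $c_j\ne0$ for $j\ge1$. Also $m\le d-2$. The theorem says that the numbers
$$h_b=c_0+\sum_{j=1}^mc_jp^{e_j}q^{b_j}$$
are integers, that $h_{(0,\dots,0)}=h$, and that $a\alpha^{h_b}\in\hull{a\alpha^h}$. This proves (i).

Let $v_j$ be the $p$-adic valuation of $c_jp^{e_j}$. For a given tuple, $v_j$ determines $e_j$. We have $v_j\ge0$, because $c_jp^{e_j}(q-1)$ is an integer.

(ii) Let $w$ be the least integer with $p^w\ge L$. The residue of $h$ modulo $p^w$ is determined by the tuple and by the numbers $\min(v_j,w)$. Any $L$ consecutive integers are distinct modulo $p^w$. So they include at most $C(w+1)^{d-2}$ non-periodic zeros, and $w+1\le2+\log_pL$.

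(iii) If $u$ has finitely many zeros, then none of them is periodic. If some $v_j$ were at least $d-1$, then varying $b_j$ would give infinitely many zeros by \eqref{eq:zero}. Hence $0\le v_j<d-1$ for all $j$, and the number of zeros is at most $Cd^{d-2}\le d^{6d^2}$.
\end{proof}

\end{document}
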